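\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Ocal}{\mathcal O}\newcommand{\Hcal}{\mathcal H}\newcommand{\Lcal}{\mathcal L}
\newcommand{\Bcal}{\mathcal B}\newcommand{\Dcal}{\mathcal D}\newcommand{\Ecal}{\mathcal E}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}\newcommand{\gd}{\mathfrak d}
\newcommand{\gee}{\mathfrak e}\newcommand{\gn}{\mathfrak n}\newcommand{\gp}{\mathfrak p}
\newcommand{\Nm}{\operatorname{N}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Jac}{\operatorname{Jac}}\newcommand{\SL}{\operatorname{SL}}\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
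\newcommand{\Dt}{\widetilde D}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Uniform and unconditional height estimates for CM curves of genus 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the discriminant of the CM field of a genus 2 curve explicitly in terms of the minimal discriminant of the curve. Unlike the bound of Frey, Le Fourn and Lorenzo Garc\'ia, ours does not assume GRH, does not depend on the real quadratic subfield, and covers non-Galois fields. We also prove an asymptotic formula for the minimal discriminant with a doubly logarithmic error term.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Serre and Tate \cite{ST68}, an abelian variety with complex multiplication acquires good reduction everywhere over a finite extension. A genus 2 curve with such a jacobian need not do so, because its stable model can have fibres made of two elliptic curves. This paper measures how much of this bad reduction there is.

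We say that a genus 2 curve $C/\overline\Q$ has \emph{CM by $K$} if the endomorphism ring of $\Jac(C)$ is the maximal order of the quartic CM field $K$. The jacobian is then simple, so $K$ is cyclic or non-Galois, and its only quadratic subfield is a real field $F$. Put
\[
\Bcal(C)=\frac1{[k:\Q]}\log\Nm(\Delta^0_{min}(C_k)),
\]
where $\Delta^0_{min}$ is the minimal discriminant of \cite[Def.~4.4]{HP} and $k$ is a large enough field of definition. This number does not depend on $k$. It vanishes if $C$ has potentially good reduction everywhere.

In 2017, Habegger and Pazuki \cite[Thm.~1.3]{HP} proved that $\log\Delta_K\le c(F)(1+\Bcal(C))$ for cyclic $K$. They deduced a finiteness theorem, and asked whether it holds without fixing $F$. Frey, Le Fourn and Lorenzo Garc\'ia then gave an explicit, conditional version.

\begin{thm}[\cite{FLL}]\label{thm:FLL}
Assume GRH. If $C$ has CM by a cyclic field $K$, then
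\[
\Delta_K\le\max\Big\{e^{e^{64}},\ (144000h_F^3R_F)^{64},\ e^{10(\Bcal(C)+\frac{\gamma_F}2+\frac14\log\Delta_F+8.4R_F+1.45)}\Big\},
\]
where $h_F$, $R_F$, $\gamma_F$ are the class number, regulator and Euler--Kronecker constant of $F$.
\end{thm}

Our main theorem removes GRH, the Galois hypothesis and the dependence on $F$, and it lowers the remaining constants.

\begin{thm}\label{thm:main}
Let $C$ be a genus $2$ curve with CM by any quartic CM field $K$. Then
\[
\frac{\Delta_K}{\Delta_F}\le\max\big\{e^{e^{60}},\ e^{\Bcal(C)/7}\big\},
\qquad\text{and hence}\qquad
\Delta_K\le\max\big\{e^{e^{61}},\ e^{2\Bcal(C)/7}\big\}.
\]
\end{thm}

\begin{cor}
If $C$ has CM by $K$ and potentially good reduction everywhere, then $\Delta_K\le e^{e^{61}}$.
\end{cor}

The inequality comes from an asymptotic formula. Write $\Delta=\Delta_K/\Delta_F$, and let $\chi$ be the quadratic Hecke character of $K/F$.

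\begin{thm}\label{thm:asym}
For $C$ as in Theorem \ref{thm:main}, define $\Ecal(C)$ by
\[
\Bcal(C)=15\log\Delta+30\,\frac{L'}{L}(1,\chi)+\Ecal(C).
\]
\begin{itemize}
\item[(i)] If $\Delta\ge e^{e^{60}}$, then $-30\log\Delta/\log\log\Delta\le\Ecal(C)\le221$.
\item[(ii)] We have $\Ecal(C)=O(\log\log\Delta)$, with an absolute implied constant.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:sharp}
Suppose that $L(s,\chi)\ne0$ for $\Re s>31/32$. Then
\[
\Bcal(C)=15\log\Delta+O(\log\log\Delta)
\qquad\text{and}\qquad
\Delta\le\max\big\{e^{e^{60}},\ e^{2\Bcal(C)/29}\big\}.
\]
\end{cor}

The hypothesis of this corollary has been announced as a theorem in recent preprints. For cyclic $K$ it follows from the zero-free half-plane for Dirichlet $L$-functions in \cite{OAI}. For general $K$ it follows from work of Cureton--Thorner and of Liu; see \cite{Liu}. Granting these results, the true exponent in the first inequality of Theorem \ref{thm:main} is $1/15$. Theorems \ref{thm:main} and \ref{thm:asym} do not use them.

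As in \cite{HP,FLL}, we compare two expressions for the Faltings height of $\Jac(C)$. The difficulty is the archimedean term. It is large when a conjugate of $\Jac(C)$ is close to a product of elliptic curves, or close to the boundary of the moduli space. We treat both cases uniformly in $F$.

In the first case we count the conjugates directly, in the spirit of \cite{BHK}. We attach to each period matrix two integers, which are archimedean analogues of those in the intersection formulas of \cite{BY,LV}. Along the way we replace the bound $|z_{12}|\ge\frac23\Delta_K^{-1/2}$ of \cite{FLL} by $|z_{12}|\ge\Delta^{-1/2}$.

In the second case we use a sieve instead of subconvexity; see \cite{Kh} for an earlier use of sieves for CM points. A Galois orbit is constrained by quadratic residue conditions to a large modulus. We detect these by the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}.

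We do not treat non-maximal orders. Nor do we obtain the list of CM curves with potentially good reduction everywhere, since our bound is far too large for a computer search.

Section \ref{sec:setup} describes the Galois orbits and the height formulas, and Section \ref{sec:L} collects estimates for $L(s,\chi)$. Sections \ref{sec:z12} and \ref{sec:trace} bound the two archimedean contributions explicitly. Section \ref{sec:fine} sharpens these bounds without tracking constants. The theorems are proved in Section \ref{sec:main}, and Section \ref{sec:ex} returns to the field $\Q(\sqrt5)$.

\section{Set-up}\label{sec:setup}

We use the following notation.
\begin{itemize}
\item $\Dcal$ is the different of $K/\Q$, and $\gd$ is the discriminant of $K/F$.
\item $D=\Delta_F$ and $\Dt=\Nm\gd$, so $\Delta=D\Dt$ and $\Delta_K=D^2\Dt\le\Delta^2$. As $K$ is not biquadratic, $\Dt$ is not a square.
\item $\Lcal=\log\Delta$, $\ell=\log\Lcal$ and $Q=D^{1/4}\Dt^{1/2}$. Thus $\Delta^{1/4}\le Q\le\Delta^{1/2}$.
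\item $d$ is the product of the odd primes $p\nmid D$ such that every prime of $F$ above $p$ ramifies in $K$. Thus $d^2\mid\Dt$ and $d\le Q$.
\item $\tau$ and $\omega$ count the divisors and the prime divisors of an integer or ideal.
\item $\rho(\gn)\le\tau(\gn)$ is the number of ideals of $\Ocal_K$ with relative norm $\gn$.
\end{itemize}

Until the end of Section \ref{sec:fine} we assume that $\ell\ge60$. We absorb constants and powers of $\Lcal$ by means of $\Lcal^{100}\le\Delta^{10^{-5}/\ell}$. From \cite{RS} we take $\pi(x)\le1.26x/\log x$ and $\sum_{p\le x}\frac{\log p}p\le\log x$, whence $\sum_{p\le x}\frac{\log p}{p-1}\le\log x+1$, as well as
\begin{equation}\label{eq:mertens}
1.78\le\frac1{\log x}\prod_{p\le x}\frac p{p-1}\le1.79\quad(x\ge e^{100}),
\qquad
\prod_{p\mid b}\frac p{p-1}\le2\ell\quad(1\le b\le\Delta^3).
\end{equation}

\begin{lem}\label{lem:tau}
For all $n\ge1$ we have $\tau(n)\le\Delta^{1/(400\ell)}n^{4/(5\ell)}\le Q^{1/6000}n^{1/75}$.
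\end{lem}

\begin{proof}
Let $\epsilon=4/(5\ell)$. The factor $(k+1)p^{-k\epsilon}$ is at most $1$ if $p\ge2^{1/\epsilon}$, and at most $1/(\epsilon\log2)$ otherwise. So
\[
\log(\tau(n)n^{-\epsilon})\le1.46\,\Lcal^{0.8665}\ell^{-1}\log(1.81\ell)\le\Lcal/(400\ell).\qedhere
\]
\end{proof}

\subsection{CM pairs}
Fix a CM type $\Phi=(\phi_1,\phi_2)$. We identify a totally imaginary $\eta\in K$ with $(\eta_1,\eta_2)\in\R^2$, where $\phi_j(\eta)=i\eta_j$, and write $|\eta|$ for the euclidean norm. A \emph{CM pair} $(I,\xi)$ consists of a fractional ideal $I$ and a totally imaginary $\xi$ with $\xi_1,\xi_2>0$ and $\xi I\bar I=\Dcal^{-1}$. We identify $(I,\xi)$ with $(aI,\xi/a\bar a)$ for $a\in K^\times$. These pairs classify the principally polarised abelian surfaces of type $(\Ocal_K,\Phi)$ \cite{ShT}. The Riemann form is $E(u,v)=\Tr_{K/\Q}(\xi u\bar v)$, and the hermitian form is given by $H(v,v)=2\sum_j\xi_j|\phi_j(v)|^2$.

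For each pair choose a symplectic basis $e_1,\dots,e_4$ of $I$, with $E(e_1,e_3)=E(e_2,e_4)=1$, whose period matrix $Z=\left(\begin{smallmatrix}z_1&z_{12}\\z_{12}&z_2\end{smallmatrix}\right)$ is Siegel reduced. Let $Y=\Im Z$, with entries $y_1,y_{12},y_2$. Then $\Phi(e_3)=z_1\Phi(e_1)+z_{12}\Phi(e_2)$, the Gram matrix of $H$ on $e_1,e_2$ is $Y^{-1}$, and
\begin{equation}\label{eq:red}
|\Re z_{12}|\le\tfrac12,\qquad 0\le2y_{12}\le y_1\le y_2,\qquad y_1\ge\tfrac{\sqrt3}2,\qquad\det Y\ge\tfrac34y_1y_2\ge\tfrac9{16}.
\end{equation}

Let $M$ be the lattice of totally imaginary elements of $\Dcal^{-1}$. It equals $\xi\Nm_{K/F}(I)$ for every pair. For nonzero $\eta\in M$, define the ideal $\gn(\eta)\subseteq\Ocal_F$ by $\eta\Ocal_F=\gn(\eta)M$. Put
\[
f(\eta)=\sqrt{\Delta_K}\,\eta_1\eta_2=\pm\Nm\gn(\eta).
\]
For an ideal $\gee\subseteq\Ocal_F$, the lattice $\gee M$ has covolume $\Nm\gee/\sqrt\Delta$. On it, $f/\Nm\gee$ is an integral quadratic form of discriminant $D$.

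\begin{lem}\label{lem:short}
Every nonzero $\eta\in M$ satisfies $|\eta|\ge\max\{Q^{-1},\Delta^{-3/8}\}$.
\end{lem}

\begin{proof}
Since $\Dcal^2=D\gd\Ocal_K$, we have $\Delta\eta^2\in\Ocal_F$. This number is irrational, as $K$ has no imaginary quadratic subfield. So $\Delta|\eta_1^2-\eta_2^2|\ge\sqrt D$, and $|\eta|\ge Q^{-1}$. Also $|f(\eta)|\ge1$ gives $|\eta|\ge\Delta_K^{-1/4}$. The geometric mean of these bounds is $\Delta^{-3/8}$.
\end{proof}

\subsection{Galois orbits}
Let $\mathfrak C$ be the group of pairs $(\ga,a)$, with $a\in F$ totally positive and $\ga\bar\ga=a\Ocal_K$, modulo the pairs $(b\Ocal_K,b\bar b)$. It acts simply transitively on the CM pairs by $(I,\xi)\mapsto(\ga^{-1}I,a\xi)$. Let $(K^r,\Phi^r)$ be the reflex type. By \cite{ShT}, the Galois orbits over $K^r$ are the orbits of the subgroup $\mathfrak C_0$ of classes $(\Nm_{\Phi^r}\gb,\Nm\gb)$, where $\gb$ runs over the ideals of $K^r$. One may take $\gb$ prime to any given integer.

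Fix one orbit $\Hcal$, and write $\av{\cdot}$ for the mean over $\Hcal$.

\begin{lem}\label{lem:orbit}
\emph{(i)} We have $\#\Hcal\ge 2^{-\omega(d)}\sqrt\Delta\,L(1,\chi)/316$.

\emph{(ii)} There are signs $\varepsilon_p$, for $p\mid d$, such that every $\eta=\xi v\bar v$ with $(I,\xi)\in\Hcal$ and $v\in I$ satisfies
\begin{equation}\label{eq:adm}
\leg{f(\eta)}p\ne-\varepsilon_p\qquad\text{for all }p\mid d.
\end{equation}
\end{lem}

We call $\eta\in M$ \emph{admissible} if it satisfies \eqref{eq:adm}.

\begin{proof}
(i) The group $\mathfrak C$ surjects onto the kernel of the norm from the class group of $K$ to the narrow class group of $F$. By the class number formula, $\#\mathfrak C\ge h_K/2h_F\ge\sqrt\Delta L(1,\chi)/4\pi^2$. It remains to prove $[\mathfrak C:\mathfrak C_0]\le2^{\omega(d)+3}$.

Consider the map $(\ga,a)\mapsto(\chi_\gp(a))_{\gp\mid\gd}$, where $\chi_\gp$ is the local norm residue character. By the Hasse norm theorem, every class in its kernel has the form $(\gb/\bar\gb,1)$. Such a class lies in $\mathfrak C_0$, by Shimura's identity $\Nm_{\Phi^r}\Nm_\Phi(\gb)=\Nm(\gb)\gb/\bar\gb$ (see \cite[Sec.~3]{KS}). So the index is at most the number of sets $S$ of primes dividing $\gd$ for which $\chi_S=\prod_{\gp\in S}\chi_\gp$ is trivial on the norms of the ideals of $K^r$.

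On the integers prime to $\Dt$, the function $\chi_S$ is a Dirichlet character of order at most $2$. For such $S$, the field that it cuts out lies in $K^r$. As $K^r$ has a single quadratic subfield, at most two characters occur. The map $S\mapsto\chi_S$ is a homomorphism. For $\gp\mid\gd$ of odd prime norm $p$, the restriction of $\chi_\gp$ to $\Z_p^\times$ is the Legendre symbol. So if $\chi_S$ is trivial, then $S$ contains no prime above an odd $p\nmid d$, and it contains all or none of the primes above each $p\mid d$. This leaves at most $2^{\omega(d)+2}$ sets in the kernel, as required.

(ii) Let $\eta,\eta'$ be two such elements with $p\nmid f(\eta)f(\eta')$. Then $\eta/\eta'\in F$ is a unit at $p$. It is also the product of a norm from $K$ and a rational $p$-unit. For a $p$-unit $a\in F$ we have $\prod_{\gp\mid p}\chi_\gp(a)=\leg{\Nm_{F/\Q}a}p$, which is $1$ if $a$ is rational. Hence $f(\eta)/f(\eta')$ is a square modulo $p$.
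\end{proof}

\subsection{Faltings heights}
Let $\chi_{10}$ be the product of the squares of the ten even theta constants, and put $\|\chi_{10}\|=|\chi_{10}(Z)|(\det Y)^5$. Let $h$ be the stable Faltings height, for the metric $(2\pi)^{-2}\int|\alpha\wedge\bar\alpha|$. For a genus 2 curve whose jacobian has good reduction everywhere over $k$, with period matrices $Z_\sigma$, we have \cite[Thm.~4.5]{HP}
\[
h(\Jac(C))=\frac{\Bcal(C)}{60}-\frac1{10[k:\Q]}\sum_{\sigma:k\to\mathbb C}\log\big(2^8\pi^{10}\|\chi_{10}\|(Z_\sigma)\big).
\]
The four CM types of $K$ are Galois conjugate. So the averaged Colmez formula \cite{AGHM}, \cite[Thm.~1.1]{YZ} and the functional equation give
\[
h(\Jac(C))=-\frac12\frac{L'}L(0,\chi)-\frac\Lcal4=\frac\Lcal4+\frac12\frac{L'}L(1,\chi)-\gamma_\Q-\log2\pi,
\]
where $\gamma_\Q$ is Euler's constant. Therefore
\begin{equation}\label{eq:E}
\Ecal(C)=-60\gamma_\Q-12\log2+\frac6{[k:\Q]}\sum_\sigma\log\|\chi_{10}\|(Z_\sigma).
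\end{equation}
The mean over $\sigma$ is an average of means over orbits $\Hcal$, one for each CM type. It thus suffices to estimate $\av{\log\|\chi_{10}\|}$. For reduced $Z$ we have
\begin{equation}\label{eq:chi10}
8\cdot10^{-5}\,(9/16)^5\min\{1,\pi|z_{12}|\}^2e^{-2\pi\Tr Y}\le\|\chi_{10}\|\le3^{40}.
\end{equation}
The lower bound is \cite[Prop.~5.6]{HP} combined with \eqref{eq:red}. For the upper bound, note that $Y\ge\frac12\operatorname{diag}(y_1,y_2)$. So each theta constant is bounded by a product of two sums in one variable. Each sum is at most $3$, and at most $3e^{-\pi y_j/8}$ if it runs over half-integers, which happens four times for each $j$. Hence $|\chi_{10}|\le3^{40}e^{-\pi\Tr Y}$, and we use $y^5\le e^{\pi y}$.

\section{Bounds on the $L$-function near $s=1$}\label{sec:L}

The function $\Lambda(s)=\Delta^{s/2}\pi^{-s-1}\Gamma(\frac{s+1}2)^2L(s,\chi)$ is entire, and $\Lambda(s)=\Lambda(1-s)$. Denote its zeros by $\varrho$. For real $s\ge1$, the Hadamard factorisation gives
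\begin{equation}\label{eq:Psi}
\Psi(s):=\frac{\Lambda'}\Lambda(s)=\frac\Lcal2-\log\pi+\frac{\Gamma'}\Gamma\Big(\frac{s+1}2\Big)+\frac{L'}L(s,\chi)=\sum_\varrho\Re\frac1{s-\varrho}.
\end{equation}
The first lemma is a variant of Stechkin's positivity argument \cite{Ste}.

\begin{lem}\label{lem:Psi}
We have $\Psi(1)\ge\Lcal/4-\ell-3$.
\end{lem}

\begin{proof}
Put $k=\lfloor\Lcal\rfloor$, $c=\frac{2k+1}{4k+1}$ and $h_j(z)=\Re(\frac1{j-z}+\frac1{j-1+z})$. The function $h_1-h_2+\dots-h_{2k}+ch_{2k+1}$ is harmonic and bounded below in the strip $0<\Re z<1$, and it tends to $0$ at infinity. At a boundary point with imaginary part $y\ne0$, it telescopes to
\[
\frac1{4k+1}\Big(\frac{(2k+1)^2}{(2k+1)^2+y^2}-\frac{(2k)^2}{(2k)^2+y^2}\Big)\ge0.
\]
So it is non-negative in the strip. Summing over the zeros gives
\[
\Psi(1)\ge\sum_{j=2}^{2k}(-1)^j\Psi(j)-c\Psi(2k+1).
\]
Insert \eqref{eq:Psi}. The constant terms contribute $(1-c)(\Lcal/2-\log\pi)\ge\Lcal/4-0.7$. The gamma terms contribute at least $-\ell$, since $\Gamma'/\Gamma$ is positive and increasing on $[3/2,\infty)$. The other terms contribute at least $2\sum_{j\ge2}\frac{\zeta'}\zeta(j)\ge4\frac{\zeta'}\zeta(2)\ge-2.3$.
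\end{proof}

\begin{lem}\label{lem:euler}
Let $L_\Delta(s)=\prod_{p\le\Delta}\prod_{\gp\mid p}(1-\chi(\gp)\Nm\gp^{-s})^{-1}$. Then
\[
L(1,\chi)\ge10^{-5}L_\Delta(1)\ge\Lcal^{-3}.
\]
\end{lem}

\begin{proof}
Put $\sigma=1+1/(8\Lcal)$. We have $|L_\Delta'/L_\Delta|\le2(\Lcal+1)$ on $[1,\sigma]$, so $L_\Delta(\sigma)\ge e^{-0.26}L_\Delta(1)$. In the same way, by \eqref{eq:mertens},
\[
\frac{L_\Delta(\sigma)}{L(\sigma,\chi)}\le\Big(\zeta(\sigma)\prod_{p\le\Delta}(1-p^{-\sigma})\Big)^2\le\Big(\frac{(8\Lcal+1)e^{0.13}}{1.78\Lcal}\Big)^2.
\]
Hence $L_\Delta(1)\le35L(\sigma,\chi)$. Next,
\[
\frac{L(\sigma,\chi)}{L(1,\chi)}\le\frac{\Lambda(\sigma)}{\Lambda(1)}=\prod_\varrho\frac{|\sigma-\varrho|}{|1-\varrho|}.
\]
By \cite[Lem.~3]{Stark}, $\zeta_K$ has at most one zero within $1/(4\log\Delta_K)$ of $1$, and such a zero is real and simple. By \cite[Lem.~8]{Stark}, if it lies within $1/(96\log\Delta_K)$ of $1$, then it is a zero of $\zeta_F$, and so not of $L(s,\chi)$. Thus at most one factor of the product exceeds $2$, and that factor is at most $25$.

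For the other zeros, $x=1-|1-\varrho|^2/|\sigma-\varrho|^2$ lies in $[0,3/4]$. The logarithm of the factor is $-\frac12\log(1-x)\le x\le2(\sigma-1)\Re\frac1{\sigma-\varrho}$. These logarithms sum to at most $2(\sigma-1)\Psi(\sigma)\le4.125$, because $\Psi(\sigma)\le\Lcal/2+2/(\sigma-1)$. Finally $35\cdot25\cdot e^{4.125}<10^5$. The second inequality follows from \eqref{eq:mertens}.
\end{proof}

The next lemma is needed only for Corollary \ref{cor:sharp}.

\begin{lem}\label{lem:qrh}
If $L(s,\chi)\ne0$ for $\Re s>31/32$, then $|\frac{L'}L(1,\chi)|\le65\ell$.
\end{lem}

\begin{proof}
Take $X=\Lcal^{32}$ in the explicit formula
\[
\sum_{\Nm\gp^j\le X}\frac{\chi(\gp)^j\log\Nm\gp}{\Nm\gp^j}\Big(1-\frac{\Nm\gp^j}X\Big)=-\frac{L'}L(1,\chi)+\frac1X\frac{L'}L(0,\chi)+\sum_\varrho\frac{X^{\varrho-1}}{\varrho(1-\varrho)}+\vartheta,
\]
where $|\vartheta|\le1$ accounts for the trivial zeros. The left side has absolute value at most $64\ell+2$. We have $\sum|\varrho(1-\varrho)|^{-1}\le\sum|1-\varrho|^{-2}\le32\Psi(1)$ and $|\frac{L'}L(0,\chi)|\le\Psi(1)+\Lcal$. So $|\frac{L'}L(1,\chi)|\le64\ell+4+33\Psi(1)/\Lcal$. We conclude with $\Psi(1)\le\Lcal/2+|\frac{L'}L(1,\chi)|$.
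\end{proof}

\section{Bounds on the off-diagonal entry of the period matrix}\label{sec:z12}

\subsection{Two integer invariants}
For $(I,\xi)\in\Hcal$, put $a_j=\sqrt{\xi_j}\,\phi_j(e_1)$ and $c_j=\sqrt{\xi_j}\,\phi_j(e_3)$. Define
\[
t_1=|a_1c_2-a_2c_1|^2,\qquad t_2=|a_1\bar c_2-\bar a_2c_1|^2,\qquad\alpha=\Tr_{K/F}(\xi e_1\bar e_3).
\]
The element $\alpha$ lies in the inverse different of $F$ and has trace $1$. So $\alpha=(x+\sqrt D)/(2\sqrt D)$ for an integer $x\equiv D\pmod 2$. Put
\[
m=\frac{D-x^2}4,\qquad n=\sqrt{\Delta_K}\,(t_1+t_2),\qquad N=4t_1t_2\Delta.
\]
Let $D_0\ge D/8$ be the odd part of $D$.

\begin{lem}\label{lem:inv}
\emph{(i)} We have $t_1=|z_{12}|^2/(4\det Y)\le1/5$ and $t_2-t_1=m/D$. Moreover $t_2\le1/2$ and $x^2\le2D$.

\emph{(ii)} The numbers $n$ and $N=(n^2-\Dt m^2)/D$ are integers, and $1\le N\le\Delta$. In particular $t_1\ge1/(2\Delta)$ and $|z_{12}|\ge\Delta^{-1/2}$.

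\emph{(iii)} There is an integer $r_0$, depending only on $(K,\Phi)$, with $r_0^2\equiv\Dt$ and $n\equiv r_0m\pmod{D_0}$.

\emph{(iv)} For $p\mid d$ we have $\leg{2Dn}p\ne-\varepsilon_p$.
\end{lem}

\begin{proof}
(i) We have $\det(\Phi e_1,\Phi e_3)=z_{12}\det(\Phi e_1,\Phi e_2)$ and $4\xi_1\xi_2|\det(\Phi e_1,\Phi e_2)|^2=1/\det Y$. This gives the formula for $t_1$, and \eqref{eq:red} gives its bound. The conjugates of $\alpha$ are $\alpha_j=2\Im(\bar a_jc_j)$. Expanding, we find $t_2-t_1=\alpha_1\alpha_2=m/D$. Thus $-1/5\le m/D\le1/4$, and the rest follows.

(ii) Consider the $M$-valued binary form
\[
G(u,v)=\xi\Nm_{K/F}(ue_1+ve_3)=\eta u^2+\eta'uv+\eta''v^2.
\]
Its coefficients have coordinates $|a_j|^2$, $2\Re(\bar a_jc_j)$ and $|c_j|^2$. Viewing them as columns, we get
\[
T:=2\eta\,{}^t\eta''+2\eta''\,{}^t\eta-\eta'\,{}^t\eta'=\begin{pmatrix}\alpha_1^2&t_1+t_2\\t_1+t_2&\alpha_2^2\end{pmatrix},\qquad\det T=-4t_1t_2.
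\]
The off-diagonal entry shows that
\begin{equation}\label{eq:n}
n=2\big(f(\eta+\eta'')-f(\eta)-f(\eta'')\big)-f(\eta')\in\Z.
\end{equation}
Let $\gamma_1,\gamma_2$ be a basis of $M$. Then $T=\sum U_{ij}\gamma_i\,{}^t\gamma_j$ for an integral symmetric matrix $U$. As $M$ has covolume $\Delta^{-1/2}$, we have $N=-\det U\in\Z$. Also $N\neq0$, because $m\ne0$ and $\Dt$ is not a square. The inequalities now follow from (i) and \eqref{eq:red}.

(iii) The dual lattice $M^*$ of $M$ is an $\Ocal_F$-module of totally imaginary elements. It generates the integral ideal $\Dcal/\sqrt D$, of norm $\Dt$. So for $\beta\in M^*$, the numbers $A=\beta_1^2+\beta_2^2$ and $b=\beta_1\beta_2/\sqrt{\Dt}$ are integers. Up to sign, $b$ is the index of $\beta\Ocal_F$ in $M^*$, so we can choose $\beta$ with $b$ prime to $D$.

Both ${}^t\beta T\beta$ and $\alpha_1\beta_1^2+\alpha_2\beta_2^2=-\Tr_{F/\Q}(\alpha\beta^2)$ are integers. Since $\alpha_j^2=\alpha_j-m/D$, their difference is $(2bn-Am)/D$. Moreover $A^2-4b^2\Dt=(\beta_1^2-\beta_2^2)^2$ is divisible by $D$. So we may take $r_0\equiv A/(2b)\pmod{D_0}$.

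(iv) Rescale so that $1\in I$ and $I$ is prime to $p$. Then $\leg{f(\xi)}p=\varepsilon_p$. The primes above $p$ ramify in $K/F$, so modulo these primes $e_1$ and $e_3$ are congruent to elements $a,c\in\Ocal_F$. Hence $G\equiv\xi(au+cv)^2\pmod{pM}$. By \eqref{eq:n}, $n\equiv2f(\xi)(ac^\sigma-a^\sigma c)^2\pmod p$, where $\sigma$ is the conjugation of $F$. The last factor is $D$ times a square.
\end{proof}

The next proof counts pairs of binary forms on the Bruhat--Tits tree, as in the treatment of the Venkov--Pall bound in \cite{ELMV}.

\begin{lem}\label{lem:mult}
At most $48\tau(N)^2$ elements of $\Hcal$ have given invariants $(x,n)$.
\end{lem}

\begin{proof}
The invariants determine $\alpha$, $T$ and $U$. If an integer $g$ divides $U$, then $\alpha^2=-\sum U_{ij}\gamma_i\gamma_j$ lies in $g(D\gd)^{-1}$. So $g$ divides $\theta^2\gd$, where $\theta=(x+\sqrt D)/2$. No rational prime divides $\theta$, and $v_\gp(\gd)\le2v_\gp(2)+1$. It follows that $v_p(g)\le1$ for odd $p$, and that $v_2(g)\le3$.

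Write $G=\sum_i(A_iu^2+B_iuv+C_iv^2)\gamma_i$, and put $X_i=\left(\begin{smallmatrix}B_i&2C_i\\-2A_i&-B_i\end{smallmatrix}\right)$. Then $X_iX_j+X_jX_i=-2U_{ij}$. So $X_1,X_2$ generate an order of reduced discriminant $4N$ in the algebra of rational $2\times2$ matrices. By the Skolem--Noether theorem, any two pairs $(X_1,X_2)$ with the same $U$ are $\GL_2(\Q)$-conjugate. Therefore the number of $\SL_2(\Z)$-classes of forms $G$ is at most twice the number of maximal orders containing one fixed pair.

We count these orders on the tree at $p$. Any two are at distance at most $v_p(4N)$. For some $X\in\{X_1,X_2,X_1+X_2\}$, the scalar $X^2$ has valuation at most $1$ if $p$ is odd, and at most $4$ if $p=2$. So $\Z_p[X]$ is a maximal quadratic order if $p$ is odd, and has conductor dividing $8$ if $p=2$. The vertices containing it lie on a line in the first case, and within distance $3$ of a line in the second. This leaves at most $v_p(4N)+1$ vertices, respectively $8(v_2(4N)+1)$. So there are at most $16\tau(4N)\le48\tau(N)$ classes of forms $G$.

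The form $G$ determines $(\xi,e_1,e_3)$ up to scaling, since $\xi e_1\bar e_1=\eta$ and $2\xi e_1\bar e_3=\alpha+\eta'$. Write $e_1\Ocal_K+e_3\Ocal_K=\mathfrak AI$. The ideal $\mathfrak g=\Nm_{K/F}\mathfrak A$ is then determined, so there are at most $\rho(\mathfrak g)$ choices for $I$. We have $\mathfrak g\mid\theta$, so $\rho(\mathfrak g)\le\tau(\mathfrak g)=\tau(\Nm\mathfrak g)$. Finally $G$ has coefficients in $\mathfrak gM$, so $(\Nm\mathfrak g)^2\mid N$.
\end{proof}

\subsection{The average over an orbit}

\begin{prop}\label{prop:z12}
We have $\av{\log(1/t_1)}\le4.82\Lcal/\ell+2$.
\end{prop}

\begin{proof}
Let $\Xi$ be the group of $(t_1,t_2)\in\R^2$ for which $m=D(t_2-t_1)$ and $n=\sqrt{\Delta_K}(t_1+t_2)$ are integers with $n\equiv r_0m\pmod{D_0}$. Its nonzero elements satisfy
\begin{equation}\label{eq:liou}
|n^2-\Dt m^2|\ge D_0,\qquad\text{and so}\qquad|t_1t_2|\ge\frac1{32\Delta}.
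\end{equation}
Let $1/(2\Delta)\le\delta\le1$. Let $J\le4\sqrt D$ be the number of values of $x$ taken by elements of $\Hcal$ with $t_1\le\delta$. Choose one such element for each value.

The differences of the corresponding points of $\Xi$ lie in the box $|t_1|\le\delta$, $|t_2|\le1/2$. By \eqref{eq:liou}, distinct points of $\Xi$ in this box have first coordinates at least $1/(32\Delta)$ apart. So the box contains at most $64\delta\Delta$ nonzero points. Each difference determines $x^2-x'^2$. If this is nonzero, it comes from at most $2\tau^*$ pairs $(x,x')$, where $\tau^*=\max_{k\le2D}\tau(k)$. Hence $J(J-2)\le128\tau^*\delta\Delta$, and $J\le15\sqrt{\tau^*\delta\Delta}$.

For given $x$, the integer $n$ lies in one class modulo $D_0$, and $0<n-m\sqrt{\Dt}\le2\delta\sqrt{\Delta_K}$. So the number of pairs $(x,n)$ is at most $J(1+16\delta\sqrt{\Dt})\le80\sqrt{\tau^*\delta\Delta}$. By Lemmas \ref{lem:mult}, \ref{lem:orbit}, \ref{lem:euler} and \ref{lem:tau}, the proportion of $\Hcal$ with $t_1\le\delta$ is at most
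\[
48\cdot80\cdot316\,\Lcal^3\,2^{\omega(d)}\sqrt{\tau^*\delta}\,\max_{N\le\Delta}\tau(N)^2\le\Delta^{2.41/\ell}\sqrt\delta.
\]
For smaller $\delta$ the proportion is zero. We conclude with $\int_0^\infty\min\{1,We^{-u/2}\}\,du=2\log W+2$.
\end{proof}

\section{Sieve bounds and the average of the trace}\label{sec:trace}

\begin{prop}\label{prop:trace}
We have $\av{\Tr Y}\le3\cdot10^9\ell^2\Lcal^{1/3}$.
\end{prop}

For $(I,\xi)\in\Hcal$ put $\eta=\xi e_2\bar e_2$. Then $2|\eta|\le H(e_2,e_2)=y_1/\det Y\le4/(3y_2)$, so $\Tr Y\le4/(3|\eta|)$. The pair is determined by $\eta$ and the integral ideal $e_2I^{-1}$, whose relative norm is $\gn(\eta)$. Define
\[
S(r)=\sum_{\substack{\eta\in M\text{ admissible}\\0<|\eta|\le r}}\rho(\gn(\eta)).
\]
By Lemma \ref{lem:short}, for every $y_0\in[1,Q]$ we have
\begin{equation}\label{eq:layer}
\av{\Tr Y}\le\frac43\Big(y_0+\int_{y_0}^Q\frac{S(1/y)}{\#\Hcal}\,dy\Big).
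\end{equation}
In view of Lemma \ref{lem:orbit}(i), our bound for $S(r)$ has to contain both factors $2^{-\omega(d)}$ and $L(1,\chi)$.

\subsection{Quadratic residue conditions in short intervals}
Call a divisor of $d$ \emph{balanced} if it equals $d_1d_2d_3$ with $d_1\le Q^{0.29}$, $d_2\le Q^{0.26}$ and $d_3\le Q^{0.47}$. Every divisor of $d$ becomes balanced after at most two primes are removed. To see this, put its primes into $d_1$ until one does not fit, and discard that prime. Do the same for $d_2$. What remains is at most $Q^{0.45}$.

Let $P(u)=au^2+bu+c\in\Z[u]$, and let $d_0\mid d$ be prime to $b^2-4ac$. For $p\mid d_0$, put $\psi_p(u)=-1$ if $\leg{P(u)}p=-\varepsilon_p$, and $\psi_p(u)=1$ otherwise.

\begin{lem}\label{lem:vdc}
Suppose that $d_0$ is balanced. Let $W(u)=\prod_{p\mid d_0}(1+\psi_p(u))$, and let $\mu$ be its mean value. Then $\mu\le\prod_{p\mid d_0}(1+3/p)$. For every interval $J$ of length $X\ge Q^{0.32}$,
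\[
\Big|\sum_{u\in J}W(u)-\mu X\Big|\le Q^{-0.001}X.
\]
\end{lem}

\begin{proof}
We have $|\sum_{u\bmod p}\leg{P(u)}p|\le1$, and $P$ has at most two roots modulo $p$. So the mean of $\psi_p$ has absolute value at most $3/p$. This bounds $\mu$.

Write $W=\sum_{q\mid d_0}\psi_q$, with $\psi_q=\prod_{p\mid q}\psi_p$. There are at most $Q^{0.0135}$ terms, by Lemma \ref{lem:tau}. Let $X'$ be the number of integers in $J$. It suffices to show that the mean of $\psi_q$ on these integers differs from its full mean by at most $11Q^{-0.015}$. For $q<Q^{0.18}$ this follows from periodicity.

Let $q\ge Q^{0.18}$. The full mean has absolute value at most $3^{\omega(q)}/q\le Q^{-0.15}$. We can write $q=q_1q_2q_3$ with
\[
q_1\le Q^{0.29},\qquad q_2\le Q^{0.26},\qquad Q^{0.18}\le q_3\le Q^{0.47}.
\]
Indeed, start from $q_i=\gcd(q,d_i)$. While $q_3$ is too small, move first $q_2$ and then $q_1$ into it.

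Let $g_1,g_2$ take values $\pm1$, let $g_1$ have period $q'\le X'$, and let $J'$ be an interval with at most $X'$ integers. Average over shifts by $hq'$ for $1\le h\le H=\lfloor X'/q'\rfloor$, and apply Cauchy--Schwarz. This gives
\[
\Big|\frac1{X'}\sum_{u\in J'}g_1(u)g_2(u)\Big|^2\le\frac{4q'}{X'}+\frac4H\sum_{h=1}^H\Big|\frac1{X'}\sum_{u,\,u+hq'\in J'}g_2(u)g_2(u+hq')\Big|.
\]
Applying this with $q_1$ and then with $q_2$, we obtain
\begin{equation}\label{eq:AA}
\Big|\frac1{X'}\sum_{u\in J}\psi_q(u)\Big|\le2\Big(\frac{q_1}{X'}\Big)^{1/2}+3\Big(\frac{q_2}{X'}\Big)^{1/4}+3A^{1/4}.
\end{equation}
Here $A$ is the mean, over $1\le h\le X'/q_1$ and $1\le k\le X'/q_2$, of
\[
\frac1{X'}\Big|\sum_u\psi_{q_3}(u)\psi_{q_3}(u+hq_1)\psi_{q_3}(u+kq_2)\psi_{q_3}(u+hq_1+kq_2)\Big|,
\]
where $u$ runs over a subinterval of $J$. By completion, the last sum is at most $X'/q_3+1+\log q_3$ times the largest complete sum twisted by an additive character. The complete sum factors over the primes $p\mid q_3$.

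Suppose that $p\nmid hk$. We claim that the product of the four shifts of $P$ has a root of odd multiplicity in $\overline{\mathbb F}_p$. The root set of $P$ has one or two elements, so it is not a union of cosets of $\mathbb F_p$. Its symmetric difference with its translate by $hq_1$ is therefore non-empty. This new set meets each coset in an even number of points, so it is not a union of cosets either. It thus differs from its translate by $kq_2$, which proves the claim.

Weil's bound, with a correction at no more than $8$ roots, now shows that the local sum is at most $\min\{p,8\sqrt p+8\}\le9\sqrt p$. If $p\mid hk$ we use the bound $p$. A proportion at most $1/e$ of the values of $h$, or of $k$, is divisible by a given $e$. So the mean of the resulting bound is at most
\[
\prod_{p\mid q_3}9\sqrt p\,\Big(1+\frac1{9\sqrt p}\Big)^2\le11^{\omega(q_3)}\sqrt{q_3}.
\]
Lemma \ref{lem:tau} gives $11^{\omega(q_3)}\le\tau(q_3)^{3.46}\le Q^{0.0223}$. Hence $A\le3\Lcal Q^{0.0223-0.085}\le Q^{-0.06}$, and \eqref{eq:AA} is at most $10Q^{-0.015}$.
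\end{proof}

Put $w=\Delta^{1/6400}$.

\begin{lem}\label{lem:sieve}
Let $d_0$ be as above, but not necessarily balanced. For each prime $p\le w$, let $\Omega_p\subset\Z/p^2\Z$ have density $g(p)\le2(p-1)/p^2$, with $\Omega_p=\emptyset$ for $p\mid d_0$. Consider the integers $u$ in an interval of length $X$ that avoid every $\Omega_p$ and have $\psi_p(u)=1$ for all $p\mid d_0$. Their number is at most
\[
12\,(X+Q^{0.33})\,2^{-\omega(d_0)}\prod_{p\mid d_0}\Big(1+\frac3p\Big)\prod_{p\le w}(1-g(p)).
\]
\end{lem}

\begin{proof}
Enlarging the interval, we may assume $X\ge Q^{0.33}$. At the cost of a factor $4$, we may assume that $d_0$ is balanced. Each integer counted then has $W(u)=2^{\omega(d_0)}$.

Let $e\le w^8$ be a product of distinct primes $p\le w$ not dividing $d_0$, and extend $g$ multiplicatively. Since $e^2\le Q^{0.01}$, Lemma \ref{lem:vdc} applies on each class modulo $e^2$, with the same $\mu$. So the integers lying in $\Omega_p$ for all $p\mid e$ have total weight $g(e)X(\mu+\vartheta_eQ^{-0.001})$, where $|\vartheta_e|\le1$. Selberg's sieve \cite[Ch.~6]{IK} bounds the sifted weight by
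\[
\frac{\mu X}{G_0}+Q^{-0.001}X\prod_{p\le w}(1+3g(p)),\qquad G_0=\sum_{e\le w^4}\prod_{p\mid e}\frac{g(p)}{1-g(p)},
\]
with $e$ squarefree as before. Choose a random $e$ by including each $p$ independently with probability $g(p)$. The mean of $\log e$ is at most $2\log w$. So Markov's inequality gives $G_0\ge\frac12\prod(1-g(p))^{-1}$. By \eqref{eq:mertens}, the second term above is at most $X\prod(1-g(p))$. The lemma follows.
\end{proof}

\subsection{A majorant for the divisor function}
Inequalities of the following type go back to van der Corput and Landreau \cite{Lan}. See \cite{Brady} for the refinements of Soundararajan and Munshi and for the use of a random divisor. We need explicit constants.

\begin{lem}\label{lem:major}
For every nonzero ideal $\gn\subseteq\Ocal_F$,
\[
\tau(\gn)\le81\sum_{\gee\mid\gn,\ \Nm\gee\le\Nm\gn^{1/3}}(4/3)^{\omega(\gee)}.
\]
\end{lem}

\begin{proof}
Choose a factorisation $\gn=\gee_1\gee_2\gee_3$ uniformly at random, and let $\Pr(\gee)$ be the probability that $\gee_1=\gee$. By symmetry, $\Nm\gee_1\le\Nm\gn^{1/3}$ with probability at least $1/3$. If $\Sigma$ denotes the sum in the statement, H\"older's inequality gives
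\[
\frac13\le\Sigma^{1/4}\Big(\sum_{\gee\mid\gn}\Pr(\gee)^{4/3}(3/4)^{\omega(\gee)/3}\Big)^{3/4}.
\]
So it suffices to bound the last sum by $\tau(\gn)^{-1/3}$. By multiplicativity we may take $\gn=\gp^{h-1}$ with $h\ge2$. Then $\Pr(\gp^j)=2(h-j)/(h(h+1))$, and we must show that
\[
\frac{2^{4/3}}{h(h+1)^{4/3}}\Big(h^{4/3}+(3/4)^{1/3}\sum_{i<h}i^{4/3}\Big)\le1.
\]
For $h=2,\dots,6$, the left side is less than $0.999$, $0.996$, $0.994$, $0.992$, $0.991$. For $h\ge7$, use $\sum_{i<h}i^{4/3}\le\frac37(h-\frac12)^{7/3}$ and put $y=1/h$. It is then enough that $2.52y+0.982(1-y/2)^{7/3}\le1+4y/3$. This holds at $y=0$ and $y=1/7$, and so in between by convexity.
\end{proof}

\subsection{Proof of Proposition \ref{prop:trace}}
We show that, for $Q^{-1}\le r\le1$,
\begin{equation}\label{eq:S}
S(r)/\#\Hcal\le10^{18}\ell^4\Lcal^{2/3}r^2+r/\Lcal.
\end{equation}
The proposition then follows from \eqref{eq:layer} with $y_0=10^9\ell^2\Lcal^{1/3}$. Note that $\#\Hcal\ge\Delta^{0.493}$, by Lemmas \ref{lem:tau}, \ref{lem:orbit} and \ref{lem:euler}.

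In a plane lattice of covolume $V$, take a basis $\gamma_1,\gamma_2$ with $\lambda=|\gamma_1|$ minimal, so that $\lambda^2\le2V$. The points $u\gamma_1+v\gamma_2$ of norm at most $r$ have $|v|\le v_0=r\lambda/V$. For each $v$, the coordinate $u$ lies in an interval of length $2r/\lambda$. In particular, there are at most $2r/\lambda+6r^2/V$ such nonzero points.

\emph{Step 1: vectors with a large integer factor.} By this count and Lemma \ref{lem:short}, at most $2r\Delta^{3/8}\Lcal+12r^2\Delta^{0.45}$ of the vectors in $S(r)$ lie in $cM$ for some integer $c>\Delta^{1/20}$. Each has $\rho(\gn(\eta))\le\tau(|f(\eta)|)^2\le\Delta^{0.027}$. Together they contribute at most $r\Delta^{0.48}$.

\emph{Step 2: the majorant.} We have $\rho(\gn)=0$ if a prime inert in $K$ divides $\gn$ exactly once. In all cases, $\rho(\gn)$ is at most the number of divisors of $\gn$ composed of primes split in $K$. By Lemma \ref{lem:major}, the remaining vectors contribute at most
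\[
81\sum_\gee(4/3)^{\omega(\gee)}A(\gee).
\]
Here $\gee$ is composed of split primes, and $\Nm\gee\le R=\Delta_K^{1/6}r^{2/3}$. The number $A(\gee)$ counts the remaining admissible $\eta\in\gee M$, with $0<|\eta|\le r$, such that no inert prime divides $\gn(\eta)$ exactly once. We have
\[
\sum_\gee\frac{(4/3)^{\omega(\gee)}}{\Nm\gee}\le\Pi:=\prod_{p\le\Delta}\ \prod_{\gp\mid p,\ \chi(\gp)=1}\Big(1+\frac4{3(\Nm\gp-1)}\Big)\le\Lcal^3.
\]
Use the coordinates $(u,v)$ in $\gee M$. The line $v=0$ has at most $2\Delta^{1/20}$ remaining vectors. Since $R\le\Delta_K^{1/6}Q^{1/3}r\le\Delta^{5/12}r$, these lines contribute at most $162\Delta^{1/20}R\,\Pi\le r\Delta^{0.48}$ in total.

\emph{Step 3: sieving the other lines.} Fix $v\ne0$, and let $P(u)=f(u\gamma_1+v\gamma_2)$. Its discriminant $Dv^2\Nm\gee^2$ is prime to $d_0=d/\gcd(d,v)$. Put $b=2\Delta_K|vf(\gamma_1)|/\Nm\gee$. We have $b\le\Delta^3$, as $|f(\gamma_1)|\le\sqrt D\,\Nm\gee$ and $|v|\le2\Delta^{1/4}$.

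Let $\nu(p)$ be the number of primes $\gp$ of $F$ of norm $p$ that are inert in $K$. Suppose that $p\nmid b$. For each such $\gp$, the condition $v_\gp(\gn(\eta))=1$ defines $p-1$ classes of $u$ modulo $p^2$. The classes for different $\gp$ are disjoint, because $p\nmid v$. So we apply Lemma \ref{lem:sieve} with $g(p)=\nu(p)(p-1)/p^2$ for $p\nmid b$, and $g(p)=0$ for $p\mid b$.

For $p\nmid b$ we have $1-g(p)\le(1+p^{-3})(1+1/p)^{-\nu(p)}$. For $p\mid d$ we have $p\mid b$ and $\nu(p)=0$. By \eqref{eq:mertens}, the line contributes to $A(\gee)$ at most
\[
12\,\zeta(3)(2\ell)^3\,2^{-\omega(d_0)}\Big(\frac{2r}\lambda+Q^{0.33}\Big)\Pi',\qquad\Pi'=\prod_{p\le w}\Big(1+\frac1p\Big)^{-\nu(p)}.
\]
Next, $\sum_{0<|v|\le v_0}2^{\omega(\gcd(d,v))}\le4\ell v_0$. We also have $v_0\le2r\Delta^{1/4}\Nm\gee^{-1/2}$, $\Nm\gee\le\Delta_K^{1/6}$ and $Q^{1/3}\Delta_K^{1/12}=\Delta^{1/4}$. These give
\[
v_0\Big(\frac{2r}\lambda+Q^{0.33}\Big)\le\frac{2\sqrt\Delta}{\Nm\gee}\,(r^2+rQ^{-1/300}).
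\]
So the lines with $v\ne0$ contribute to $S(r)$ at most
\begin{equation}\label{eq:lines}
8\cdot10^4\,\ell^4\,2^{-\omega(d)}\sqrt\Delta\;\Pi\,\Pi'\,(r^2+rQ^{-1/300}).
\end{equation}

\emph{Step 4: the Euler products.} In $\Pi\,\Pi'/L_\Delta(1)$, a split prime $\gp$ contributes $1+1/(3\Nm\gp)$. An inert prime contributes $1$ if its norm is a prime $p\le w$, and $1+1/\Nm\gp$ otherwise. So the factor at $p$ is at most $(1-1/p)^{-2/3}$ for $p\le w$, and at most $(1-1/p)^{-2}$ for $w<p\le\Delta$. By \eqref{eq:mertens} and Lemma \ref{lem:euler},
\[
\Pi\,\Pi'\le2\cdot10^5\Lcal^{2/3}L_\Delta(1)\le2\cdot10^{10}\Lcal^{2/3}L(1,\chi).
\]
Insert this in \eqref{eq:lines} and use Lemma \ref{lem:orbit}(i). With Steps 1 and 2, this proves \eqref{eq:S}.\qed

\section{A sharper bound for the infinite part of the height}\label{sec:fine}

This section is needed only for Theorem \ref{thm:asym}(ii). Implied constants are absolute, $\Delta$ is sufficiently large, and $\epsilon=10^{-5}$.

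\begin{prop}\label{prop:trace2}
We have $\av{\Tr Y}\ll\ell$.
\end{prop}

\begin{proof}
We use \eqref{eq:layer} with $y_0=\ell$, and \eqref{eq:S} for $y>\Lcal$. It then suffices to prove $S(r)\ll\ell^2r^2\#\Hcal$ for $1/\Lcal\le r\le1$.

Remove at most two primes from $d$ to get a balanced $d^*$. Put $W(\eta)=2^{\omega(d^*)}$ if \eqref{eq:adm} holds for all $p\mid d^*$, and $W(\eta)=0$ otherwise. The symbol $\leg{f(\eta)}p$ has mean zero on $M/pM$. So the mean $\mu$ of $W$ on $M$ satisfies $1\le\mu\le\prod_{p\mid d}(1+2/p)\ll\ell^2$.

Use the coordinates $(u,v)$ in $M$. Let $\mathcal R$ be the square of side $2r$ centred at $0$ with a side parallel to $\gamma_1$. It meets the lines $|v|\le v_0$ in intervals of length $X=2r/\lambda$. Here $X\ge Q^{1/2}/\Lcal$, and $v_0\ge\Delta^{1/8}/\Lcal$ by Lemma \ref{lem:short}. We claim that
\begin{equation}\label{eq:level}
\sum_{\eta\in\mathcal R\cap\ga M}W(\eta)=\frac{4r^2\sqrt\Delta}{\Nm\ga}\big(\mu+O(\Delta^{-\epsilon})\big)\qquad\text{for $\ga$ prime to $d$ with }\Nm\ga\le\Delta^\epsilon.
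\end{equation}
Fix a class of $(u,v)$ modulo $e=\Nm\ga$. Let $\mu(v)$ be the mean of $W$ on the line $v$. It depends only on $g=\gcd(v,d^*)$. If $g\le\Delta^{0.01}$, split $u$ into classes modulo $eg$ and apply Lemma \ref{lem:vdc} to $d^*/g$. The line then contributes $(X/e)(\mu(v)+O(\tau(d)Q^{-0.001}))$. There are only $O(\tau(d)v_0\Delta^{-0.01})$ other lines, and they are negligible. By M\"obius inversion, the sum of $\mu(v)$ over our class is $2v_0\mu/e+O(\tau(d)^3)$. This proves \eqref{eq:level}.

We now use the decomposition of Erd\H os and Shiu \cite{Shiu}. Let $z=\Delta^{\epsilon/3}$. For nonzero $\eta\in\mathcal R\cap M$, order the prime power factors of the prime-to-$d$ part of $\gn(\eta)$ by the norms of their primes. Write this part as $\ga\gb$, where $\ga$ is the longest initial product of norm at most $z$. Let $P$ be the minimum of $z$ and the norms of the primes dividing $\gb$. Define $j\ge1$ by $z^{1/(j+1)}<P\le z^{1/j}$. Then $\rho(\gn(\eta))\le c^j\rho(\ga)$ for an absolute constant $c$. Fix a constant $A$ with $e^{A/2}>2c$.

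If $j\ge4$, then either $\Nm\ga>z^{1/2}$, or $\ga\gb$ is divisible by a proper prime power with norm in $[z^{1/2},z]$. Discard the $\eta$ with the second property, and also those with $\Nm\ga>z^{1/2}$ and $P\le e^{4A}$. By \eqref{eq:level}, their total weight is $O(\mu r^2\sqrt\Delta\,z^{-1/5})$. They are negligible, because $\rho(\gn(\eta))\le\Delta^{o(1)}$.

Fix $j$ and $\ga$. The ideal $\gb$ has no prime factor of norm at most $z^{1/(j+1)}$. By \eqref{eq:level} and Selberg's sieve, the weight of these $\eta$ is
\[
\ll j^2\,\frac{\mu r^2\sqrt\Delta}{\Nm\ga}\prod_{\Nm\gp\le z,\ \gp\nmid d}\Big(1-\frac1{\Nm\gp}\Big).
\]
The primes dividing $\ga$ have norm at most $z^{1/j}$. For $j\ge4$ we also have $\Nm\ga>z^{1/2}$, and Rankin's trick with the exponent $Aj/\log z\le1/4$ gives
\[
\sum_\ga\frac{\rho(\ga)}{\Nm\ga}\ll e^{-Aj/2}\prod_{\Nm\gp\le z,\ \gp\nmid d}\Big(1+\frac{1+\chi(\gp)}{\Nm\gp}\Big).
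\]
For $j\le3$ this bound is immediate. Summing over $j$, we obtain $2^{\omega(d)}S(r)\ll\mu r^2\sqrt\Delta\,L_\Delta(1)$. Lemmas \ref{lem:euler} and \ref{lem:orbit} finish the proof.
\end{proof}

\begin{prop}\label{prop:z122}
We have $\av{\log(1/t_1)}\ll\ell$.
\end{prop}

\begin{proof}
Let $\Delta^{-\epsilon/20}\le\delta\le1$. We show that the proportion of $\Hcal$ with $t_1\le\delta$ is $O(\delta\Lcal^A)$, for an absolute constant $A$. Since $t_1\ge1/(2\Delta)$, the choice $\delta=\Lcal^{-A-1}$ then gives the result.

Write $n=r_0m+D_0k$ and $\kappa=(\sqrt{\Dt}-r_0)/D_0$. The condition $0<t_1\le\delta$ becomes
\begin{equation}\label{eq:window}
\kappa m<k\le\kappa m+H,\qquad H=2\delta\sqrt{\Delta_K}/D_0\asymp\delta\sqrt{\Dt}.
\end{equation}
The integer $N$ divides
\[
P_x(k)=\frac{n^2-\Dt m^2}{D_0}=D_0k^2+2r_0mk+\frac{r_0^2-\Dt}{D_0}m^2.
\]
Landreau's inequality \cite{Lan} gives $\tau(N)^2\ll\sum_{e\mid N,\ e\le\Delta^{\epsilon/20}}\tau(e)^c$ for an absolute constant $c$. Fix such an $e$, and let $\varpi_x(e)$ be the density of the $k$ with $e\mid P_x(k)$. Let $\mathcal K_x$ be the set of those $k$ that also satisfy Lemma \ref{lem:inv}(iv) at all primes $p\mid d$ with $p\nmid e$. It is periodic modulo $q=ed$, and its density is
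\[
\vartheta_x=\varpi_x(e)\prod_{p\mid d,\ p\nmid e}\frac{p+1}{2p}\le2\ell\,\tau(e)\,2^{-\omega(d)}\varpi_x(e).
\]
Let $x\equiv D\pmod2$ run over $x^2\le2D$. We claim that
\begin{equation}\label{eq:pairs}
\#\{(x,k):\ k\in\mathcal K_x\text{ satisfies \eqref{eq:window}}\}\ll H\sum_x\vartheta_x+\Delta^{1/2-2\epsilon}.
\end{equation}

Suppose first that $\Dt\ge\Delta^\epsilon$, so that $H/e\gg\Dt^{0.4}$. Fix $x$ and a class of $k$ modulo $e$. Expand the product of the indicator functions $\frac12(1+\varepsilon_p\leg{2Dn}p+1_{p\mid n})$. Since $d\le\Dt^{1/2}$, the P\'olya--Vinogradov inequality gives the expected count with an error $O(\Dt^{0.3})$. This is smaller than the main term, and \eqref{eq:pairs} follows.

Suppose now that $\Dt<\Delta^\epsilon$, so that $q\le\Delta^\epsilon$. On a progression $x=x_0+2qj$, the set $\mathcal K_x$ is constant. The number of $k$ is then a function of $\kappa m/q$ modulo $1$, with mean $H\vartheta_x$ and total variation at most $2q$. Moreover $\kappa m/q$ is a quadratic polynomial in $j$ with leading coefficient $-\kappa q$.

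For $1\le h\le\Delta^{3\epsilon}$, choose coprime $a,b$ with $1\le b\le2\sqrt D$ and $|bh\kappa q-a|\le1/(2\sqrt D)$. Apply \eqref{eq:liou} to $(m,n)=(bhq,\ r_0bhq+D_0a)$. It gives $2bhq\sqrt{\Dt}\ge\sqrt D$, and so $b\ge D^{1/4}$. Weyl's inequality therefore saves a factor $D^{1/10}$ in the exponential sum of frequency $h$. By the Erd\H os--Tur\'an inequality, $\kappa m/q$ has discrepancy $O(\Delta^{-3\epsilon})$ on the progression. Koksma's inequality now gives \eqref{eq:pairs}.

It remains to sum over $e$ and $x$. If $p\mid D_0$, then $p^2\nmid\Dt$, so $p$ does not divide both $r_0$ and $(r_0^2-\Dt)/D_0$. Hence the content of $P_x$ divides the squarefree number $\gcd(D_0,x)$. The roots modulo $p^i$ of a primitive quadratic polynomial have density $O(p^{-\lceil i/2\rceil})$. Therefore
\[
\sum_x\sum_{e\le\Delta}\tau(e)^{c+1}\varpi_x(e)\ll\Lcal^{O(1)}\sum_x\tau(\gcd(D,x))^{O(1)}\ll\sqrt D\,\Lcal^{O(1)}.
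\]
By Lemma \ref{lem:mult}, there are $O(2^{-\omega(d)}\delta\sqrt\Delta\,\Lcal^{O(1)})$ elements of $\Hcal$ with $t_1\le\delta$. We conclude with Lemmas \ref{lem:orbit} and \ref{lem:euler}.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
The bound $\Ecal(C)\le221$ follows from \eqref{eq:E} and \eqref{eq:chi10}. By Lemma \ref{lem:inv}(i), $t_1\le\min\{1,|z_{12}|^2\}$. So \eqref{eq:chi10} gives, on every orbit,
\[
\av{\log\|\chi_{10}\|}\ge-13-\av{\log(1/t_1)}-2\pi\av{\Tr Y}.
\]
For $\ell\ge60$, Proposition \ref{prop:trace} implies $2\pi\av{\Tr Y}\le\Lcal/(20\ell)$. With Proposition \ref{prop:z12} and \eqref{eq:E}, we obtain
\begin{equation}\label{eq:final}
\Ecal(C)\ge-29.3\,\Lcal/\ell.
\end{equation}
This proves (i). Using Propositions \ref{prop:trace2} and \ref{prop:z122} instead, we get (ii) for large $\Delta$. The other values of $\Delta$ involve only finitely many curves.
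\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\Delta\ge e^{e^{60}}$. By \eqref{eq:Psi}, we have $15\Lcal+30\frac{L'}L(1,\chi)\ge30\Psi(1)$. So Lemma \ref{lem:Psi} and \eqref{eq:final} give
\[
\Bcal(C)\ge\frac{15}2\Lcal-30\ell-90-29.3\,\frac\Lcal\ell\ge7\Lcal.
\]
This is the first inequality. The second follows from $\Delta_K\le\Delta^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The asymptotic formula follows from Theorem \ref{thm:asym}(ii) and Lemma \ref{lem:qrh}. For $\ell\ge60$, the same lemma and \eqref{eq:final} give $\Bcal(C)\ge15\Lcal-1950\ell-29.3\Lcal/\ell\ge14.5\Lcal$.
\end{proof}

\section{An example: the real field $\Q(\sqrt5)$}\label{sec:ex}

The cyclic quartic CM fields containing $\Q(\sqrt5)$ are $\Q(\zeta_5)$ and its twists by the positive fundamental discriminants $q$ prime to $5$. They have $\Delta=25q^2$. Under the hypothesis of Corollary \ref{cor:sharp}, every curve with CM by such a twist satisfies $\Bcal(C)=30\log q+O(\log\log q)$.

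Among these fields, a search up to $\Delta_K\le4\cdot10^6$ in \cite{FLL} found two curves with potentially good reduction everywhere, with $\Delta_K=125$ and $\Delta_K=8000$. It is conjectured there that no others exist. Theorem \ref{thm:main} shows unconditionally that any other has $\Delta_K\le5e^{e^{60}}$. We do not settle the conjecture.

\end{document}
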